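\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\les}{\lesssim}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jp}[1]{\langle#1\rangle}

\begin{document}
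\title[Unconditional global well-posedness of NLS on flat tori]{Unconditional global well-posedness of the energy-critical nonlinear Schr\"odinger equations on arbitrary flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing energy-critical nonlinear Schr\"odinger equation has exactly one global solution in $L^\infty_{\rm loc}H^1$ for each $H^1$ datum, on every flat torus and every waveguide of dimension $d\ge3$. In high dimensions, global well-posedness was known on rectangular tori, with uniqueness in an auxiliary space. For the focusing equation, we prove global existence whenever the mass and the energy confine the solution to a bounded subset of $H^1$. On rectangular tori this criterion is sharp.

The proofs use a regularity criterion for weak solutions, obtained by an induction on frequency-dependent time scales. We also remove the $N^\ep$ loss from the supercritical Strichartz estimates on non-rectangular tori.
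\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases}
iu_t+\De u=\pm|u|^{\frac4{d-2}}u=:\cN(u)\\
u(0)=u_0\in H^1(\M)
\end{cases}
\end{equation}
on $\M=\R^d/\Lambda$, where $d\ge3$ and $\Lambda$ is any discrete subgroup of $\R^d$. If $\Lambda$ has rank $d$, then $\M$ is a flat torus, called \emph{rectangular} when $\Lambda$ has an orthogonal basis. Smaller ranks give the waveguides $\R^m\times\T^{d-m}$. The sign $+$ is defocusing and the sign $-$ is focusing. With $2^*=\frac{2d}{d-2}$, the mass and the energy are
\[
M(u)=\int|u|^2dx,\qquad E(u)=\int\frac12|\na u|^2\pm\frac1{2^*}|u|^{2^*}dx.
\]
A \emph{weak solution} on an interval $J$ is a distributional solution $u\in L^\infty_{\rm loc}(J;H^1)$. We always take its weakly continuous representative. No energy inequality is assumed.

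On rectangular tori, Kwak and Kwon \cite{KK} proved local well-posedness in all dimensions, with uniqueness in $C^0H^1\cap Y^1$. Here $Y^1$ is the space of \cite{HTT11}; see Section \ref{sec:spaces}. Kwak \cite{Kwak} then showed that the defocusing solutions are global. Our local result needs neither the rectangular shape nor the auxiliary space.

\begin{prop}\label{prop:LWP}
For either sign and every $u_0\in H^1(\M)$, \eqref{NLS} has a unique maximal solution in $C^0(J;H^1)$. It conserves mass and energy, belongs to $Y^1$ on compact subintervals of $J$, and depends continuously on $u_0$.
\end{prop}

Our first main result concerns the defocusing equation.

\begin{thm}\label{thm:defocusing}
Let $d\ge3$ and take the defocusing sign. For every $u_0\in H^1(\M)$, the solution $u$ of Proposition \ref{prop:LWP} is global, and
\[
\sup_{t\in\R}\norm u_{L^{\frac{2d+4}{d-2}}([t,t+1]\times\M)}\le C(\M,\norm{u_0}_{H^1}).
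\]
Every weak solution with datum $u_0$, on any interval containing $0$, coincides with $u$.
\end{thm}

Uniqueness of weak solutions was recently proved on $\R^3,\T^3,\R^4,\T^4$ by Chen, Holmer, and Shen \cite{CHS}. To our knowledge, it is new for every $d\ge5$, and global existence is new on non-rectangular tori. By Bieberbach's theorem, every compact flat manifold is a finite quotient of a flat torus. Since uniqueness preserves the symmetries of the data, Theorem \ref{thm:defocusing} holds on all such manifolds as well.

We turn to the focusing equation. For $\mu>0$ and $E_1\in\R$, let
\[
\Omega(\mu,E_1)=\{f\in H^1(\M):M(f)=\mu,\ E(f)<E_1\}.
\]
Each path component of this set is invariant under the flow.

\begin{thm}\label{thm:focusing}
Let $d\ge3$, take the focusing sign, and let $\cC$ be a path component of $\Omega(\mu,E_1)$.
\begin{enumerate}
\item If $\cC$ is bounded in $H^1$, every solution with datum in $\cC$ is global.
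\item If $\M$ is a rectangular torus and $\cC$ is unbounded, then $\cC$ contains smooth data whose solutions blow up in finite time.
\end{enumerate}
\end{thm}

Thus, on a rectangular torus, all solutions in $\cC$ are global if and only if $\cC$ is bounded.

The earlier results on rectangular tori are due to Yue \cite{Yue} for $d=4$, Kwak \cite{Kwak} for $d\ge4$, and Chen and Wang \cite{CW} for the standard $\T^3$. Let $W=(1+\frac{|x|^2}{d(d-2)})^{-\frac{d-2}2}$ be the ground state on $\R^d$. Let $c_0>0$ be the least constant for which
\[
\norm f_{2^*}^2\le\norm W_{2^*}^2\norm{\na W}_2^{-2}\big(\norm{\na f}_2^2+c_0M(f)\big)
\]
holds on $\M$. These works assume
\begin{equation}\label{eq:old}
\norm{\na u_0}_2^2+c_0M(u_0)<\norm{\na W}_2^2,\qquad E(u_0)<E(W)-\tfrac{c_0}2M(u_0).
\end{equation}
A function giving equality in the first condition violates the second. Hence \eqref{eq:old} places $u_0\ne0$ in a bounded component, and Theorem \ref{thm:focusing} contains these global existence results. The improvement can be made explicit: for $d\ge5$, the linear mass correction in \eqref{eq:old} can be replaced by a superlinear one.

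\begin{cor}\label{cor:explicit}
Let $\M$ be a flat torus, $d\ge5$, and $\kappa=\min\{\frac d4,\frac d{d-2}\}>1$. There is $C=C(\M)$ such that the focusing solution is global whenever
\[
M(u_0)\le1,\qquad\norm{\na u_0}_2<\norm{\na W}_2,\qquad E(u_0)<E(W)-CM(u_0)^\kappa.
\]
\end{cor}

To treat general lattices we need the following linear estimate.

\begin{thm}\label{thm:Strichartz}
Let $d\ge1$, $p>\frac{2(d+2)}d$, and $N\ge1$. If $f\in L^2(\M)$ has Fourier support in a ball of radius $N$, then
\[
\norm{e^{it\De}f}_{L^p([0,1]\times\M)}\les_{p,\M}N^{\frac d2-\frac{d+2}p}\norm f_{L^2}.
\]
\end{thm}

With an additional factor $N^\ep$, this is due to Bourgain and Demeter \cite{BD}; see also \cite{DGGM}. The factor was removed on rectangular tori by Killip and Vi\c san \cite{KV16}, following Bourgain \cite{Bo}, and on the corresponding waveguides by Barron \cite{Bar}.

\begin{rem}
We do not know whether Theorem \ref{thm:focusing}(2) holds on every flat torus; our blow-up argument uses reflections. For $d=3$, Theorem \ref{thm:focusing}(1) relies on the recent Euclidean theorem of Su and Zhao \cite{SZ}.
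\end{rem}

The critical theory on periodic domains began with Herr, Tataru, and Tzvetkov \cite{HTT11,HTT14}. Large data were treated by Ionescu and Pausader \cite{IP,IP2} on $\T^3$ and $\R\times\T^3$. For other waveguides see \cite{Zhao,YYZ}, and for non-algebraic nonlinearities on waveguides see \cite{Luo}. Uniqueness in $C^0H^1$ on $\T^3$ and $\T^4$ was proved by Chen and Holmer \cite{CH19,CH22} through the Gross--Pitaevskii hierarchy. Quadratic nonlinearities are treated in \cite{Shen}. The proof in \cite{CHS} uses stability of the flow in $H^{-1}$, which comes from multilinear estimates for the cubic and quintic terms. Such estimates are not available for a small non-algebraic power.

Our argument has three steps. First, we prove a variant of the bilinear estimate of \cite{KK} that requires only an $\ell^\infty$ bound on the dyadic pieces of the potential. As a consequence, a single Lebesgue norm controls the nonlinearity, and an inverse inequality holds without frequency localization. This avoids one of the main difficulties in \cite{Kwak}.

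Second, we show that a weak solution without concentration lies in $Y^1$ (Proposition \ref{prop:regularity}). No bootstrap in $Y^1$ can start directly, since that norm is not known to be finite. We instead measure the frequencies below $K$ on time intervals of length $LK^{-2}$, for all $K$ at once. This quantity is finite for each $L$ and obeys an estimate uniform in $L$, so we can let $L\to\infty$. Frequency-dependent time intervals are familiar from \cite{BGT}.

Third, we exclude blow-up using the weak scattering limits introduced in \cite{Kwak}. We replace the iterated limit used there by a count of orthogonal frames, so that only qualitative scattering on $\R^d$ is needed.

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:Strichartz} proves Theorem \ref{thm:Strichartz}. The nonlinear estimates are in Section \ref{sec:nonlinear}. Section \ref{sec:local} treats weak solutions and the local theory. The global results are proved in Section \ref{sec:global}.

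\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Implicit constants may depend on $\M$. The letter $\delta$ denotes small positive constants, and $C_0$ is a fixed large dyadic number. We set
\[
a=\frac4{d-2},\quad p_c=\frac{2(d+2)}d,\quad p_*=\frac{2(d+2)}{d-2},\quad\sigma(p)=\frac d2-\frac{d+2}p.
\]
We write $\norm\cdot_p$ for the $L^p$ norm in all variables, and $S(I)=L^{p_*}_{t,x}$ over the time interval $I$. The symbol $w^\pm$ stands for $w$ or $\bar w$.

Functions on $\M$ are identified with $\Lambda$-periodic functions on $\R^d$. Fix a smooth radial $\chi$ with $\chi=1$ on $\{|\xi|\le1\}$ and $\chi=0$ on $\{|\xi|\ge2\}$. For dyadic $N\ge1$, $P_{\le N}$ is the multiplier $\chi(\xi/N)$, and $P_{\le N}=0$ for $N<1$. We put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$, and write $u_N=P_Nu$ and so on. The homogeneous projections on $\R^d$ are $\dot P_\nu$, $\nu\in2^\Z$. For $\Sigma\subset\Z^d$, $\Pi_\Sigma$ is the sharp Fourier projection to $\Sigma+[0,1)^d$.

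Let $G_0(\zeta)=\pm|\zeta|^a$, $G_1=\partial_\zeta\cN$, and $G_2=\partial_{\bar\zeta}\cN$. Then
\begin{equation}\label{eq:linearize}
\begin{gathered}
\cN(u)=G_0(u)u,\qquad\na\cN(u)=G_1(u)\na u+G_2(u)\na\bar u,\\
\cN(u+w)-\cN(u)=\int_0^1\big(G_1(u+\vt w)w+G_2(u+\vt w)\bar w\big)d\vt.
\end{gathered}
\end{equation}
Put $\beta=3/d$, so that $\beta\le1$ and $\beta<a$. By homogeneity, each $G\in\{G_0,G_1,G_2\}$ satisfies
\begin{equation}\label{eq:Holder}
|G(\zeta)-G(\zeta')|\les|\zeta-\zeta'|^\beta(|\zeta|+|\zeta'|)^{a-\beta}.
\end{equation}

\subsection{Function spaces}\label{sec:spaces}
For $f:\R\to L^2(\M)$, let $\norm f_{V^2}^2$ be the supremum of $\sum_j\norm{f(t_j)-f(t_{j-1})}_2^2$ over finite increasing sequences. Functions on a bounded interval $I$ are extended by zero. Following \cite{HTT11,HTT14}, we define
\[
\norm u_{Y^0(I)}^2=\sum_{k\in\Z^d}\norm{1_Ie^{-it\De}\Pi_{\{k\}}u}_{V^2}^2,\qquad
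\norm u_{Y^1(I)}=\norm u_{Y^0(I)}+\norm{\na u}_{Y^0(I)}.
\]
Let $\norm f_{\cF^0(I)}$ be the supremum of $|\int_I\int f\bar z\,dx\,dt|$ over all $z$ with bounded Fourier support and $\norm z_{Y^0(I)}\le1$. Put $\norm f_{\cF^1}=\norm f_{\cF^0}+\norm{\na f}_{\cF^0}$.

\begin{lem}\label{lem:Y}
The following hold.
\begin{enumerate}
\item $Y^0(I)\subset L^\infty L^2$. Bounded Fourier multipliers and restrictions to subintervals are bounded on $Y^0$, and $\norm u_{Y^1}^2\sim\sum_NN^2\norm{u_N}_{Y^0}^2$. A weakly continuous $u\in Y^1(I)$ is continuous in $H^1$.
\item If $t_0\in I$ and $j\in\{0,1\}$, then $\norm u_{Y^j(I)}\les\norm{u(t_0)}_{H^j}+\norm{(i\partial_t+\De)u}_{\cF^j(I)}$ whenever Duhamel's formula holds.
\item For $p>2$, an $L^p(I\times\M)$ bound for free waves with data in the range of $\Pi_\Sigma$ extends to $\Pi_\Sigma Y^0(I)$.
\item For $p\ge2$, $\norm{u(t)-e^{i\tau\De}u(t-\tau)}_{L^p_tL^2_x}\les|\tau|^{1/p}\norm u_{Y^0}$.
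\end{enumerate}
\end{lem}

\begin{proof}
Items (1)--(3) are standard \cite{HHK,HTT11,HTT14}. Item (2) follows by testing against step functions, and (3) follows from $V^2\subset U^p$. For (4), put $f=e^{-it\De}u$ and let $\tau>0$. Then
\[
\int_\R\norm{f(t)-f(t-\tau)}_2^2dt=\int_0^\tau\sum_{j\in\Z}\norm{f(t+j\tau)-f(t+(j-1)\tau)}_2^2dt\le\tau\norm u_{Y^0}^2.
\]
Interpolate with the case $p=\infty$.
\end{proof}

\subsection{Global well-posedness of NLS on $\R^d$}
We say that $\phi\in\dot H^1(\R^d)$ \emph{scatters} if it is the datum of a global Euclidean solution in $C^0\dot H^1\cap S(\R)$.

\begin{prop}\label{prop:Euclid}
Let $d\ge3$. For the defocusing sign, every $\phi\in\dot H^1(\R^d)$ scatters \cite{CKSTT,RV,Vi}. For the focusing sign, $\phi$ scatters if $E(\phi)<E(W)$ and $\norm{\na\phi}_2<\norm{\na W}_2$ \cite{KV10,Do,SZ}.
\end{prop}

\begin{lem}\label{lem:Euclid}
Let $U\in L^\infty(J;\dot H^1(\R^d))\cap S(J)$ be a weakly continuous distributional solution. Then $\na U\in L^{p_c}(J\times\R^d)$ and $U\in C^0\dot H^1$. Moreover, $U$ is determined by its value at one time.
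\end{lem}

\begin{proof}
On bounded intervals, $U^h=U(\cdot,\cdot+h)-U$ belongs to $L^\infty(L^2\cap L^{2^*})\subset L^{p_c}_{t,x}$. It solves a linear equation whose potentials lie in $L^{(d+2)/2}(J\times\R^d)$. Split $J$ into finitely many intervals on which $\norm U_S$ is small. The Strichartz estimates give $\norm{U^h}_{p_c}\les_U|h|$. Hence $\na U\in L^{p_c}$ and $\na\cN(U)\in L^{p_c'}$, and continuity follows from Duhamel's formula. For uniqueness in $C^0\dot H^1$, see \cite{TV}.
\end{proof}

\section{Strichartz estimates on arbitrary flat tori}\label{sec:Strichartz}

Suppose first that $\M$ is a torus. Write $e(y)=e^{2\pi iy}$. After a linear change of variables and a conjugation, a free wave has the form
\[
u(t,x)=\sum_{k\in\Z^d}c_ke\big(k\cdot x+\tfrac t2k\cdot Qk\big),\qquad x\in\R^d/\Z^d,
\]
with $Q$ real, symmetric, and positive definite. Let $K_N$ be this sum with $c_k=\chi(k/N)^2$, and put $\varphi(t)=N^{-d}\norm{K_N(t)}_\infty\les1$. We study the sets
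\[
\mathcal M_H=\{t\in[-1,1]:\varphi(t)\ge H^{-d/2}\},\qquad1\le H\le N^c,
\]
where $c>0$ is small and $N$ is large. On a rectangular torus, $K_N$ factors into one-dimensional sums. In the general case we use a lattice-point bound of the kind familiar from \cite{Go}, and show that all the resulting rational approximations to $tQ$ are proportional.

\begin{lem}\label{lem:arcs}
The set $\mathcal M_H$ is covered by $O_\ep(H^\ep)$ sets of the form
\begin{equation}\label{eq:arcs}
\bigcup_{1\le q\le CH/m}\ \bigcup_{|b|\le Cqm}\Big\{t:\Big|t-\vt\frac bq\Big|\le\frac{CH}{N^2qm}\Big\}.
\end{equation}
Here $b,q$ are integers, and the real parameters satisfy $1\le m\le CH$ and $\vt\ge1/(Cm)$.
\end{lem}

\begin{proof}
\emph{Step 1: rational approximation.} Let
\[
\mathcal Z(t)=\{(h,n)\in\Z^{2d}:|h|\le N,\ |tQh-n|\le1/(4N)\}.
\]
Weyl differencing and Poisson summation give
\[
|K_N(t,x)|^2\les N^d\sum_{|h|\le4N}\sum_{n\in\Z^d}\jp{N(tQh-n)}^{-10d}\les N^d\,\#\mathcal Z(t).
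\]
For the last inequality, cover the region $|h|\le4N$, $|tQh-n|\le2^j/N$ by $O(2^{jd})$ translates of half the convex body defining $\mathcal Z(t)$. Taking differences shows that each translate contains at most $\#\mathcal Z(t)$ lattice points.

Let $t\in\mathcal M_H$. Then $\#\mathcal Z(t)\gtrsim(N/H)^d\gg N^{d-1}$. Since $h$ determines $n$, the vectors $h$ occurring in $\mathcal Z(t)$ span $\R^d$. For two elements of $\mathcal Z(t)$, the integer
\[
h\cdot n'-h'\cdot n=h\cdot(n'-tQh')-h'\cdot(n-tQh)
\]
has modulus at most $1/2$, so it vanishes. The span of $\mathcal Z(t)$ is therefore isotropic and has dimension at most $d$. Thus it is the graph of a rational symmetric matrix $B$.

Let $D$ be the index in $\Z^d$ of $\Gamma=\{h\in\Z^d:Bh\in\Z^d\}$. The symmetric convex body $\mathcal B=\{h:|h|\le N,\ |(tQ-B)h|\le1/N\}$ contains $d$ independent vectors of $\Gamma$. Hence $d\mathcal B$ contains a fundamental domain of $\Gamma$, and $\#\mathcal Z(t)\le\#(\Gamma\cap\mathcal B)\les|\mathcal B|/D$. If $\beta_1,\dots,\beta_d$ are the eigenvalues of $Q^{-1/2}BQ^{-1/2}$, computing the volume gives
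\begin{equation}\label{eq:height}
D\prod_{j=1}^d(1+N^2|t-\beta_j|)\les H^d.
\end{equation}
In particular, $D\les H^d$, $|B-tQ|\les H^dN^{-2}$, and $|B|\les1$. Also, $DB$ is an integer matrix.

\emph{Step 2: proportionality.} Let $B,B'$ correspond to $t,t'\in\mathcal M_H$. Each number $B_{ij}B'_{kl}-B_{kl}B'_{ij}$ is $O(H^dN^{-2})$ and lies in $(DD')^{-1}\Z$, so it is zero. Hence there is a primitive integer matrix $B_0$ such that every $B$ has the form $\frac b{q_0}B_0$, with $q_0\ge1$ and $\gcd(b,q_0)=1$. If all $B$ vanish, we take $B_0$ to be the identity.

A nonzero $B$ satisfies $|B|\ge1/D\gg H^dN^{-2}$, so all its $\beta_j$ lie between $t/2$ and $2t$. After changing the sign of $B_0$ if necessary, the eigenvalues $\tau_j$ of $Q^{-1/2}B_0Q^{-1/2}$ are therefore positive and comparable to $\tau=|B_0|$. We have $1\le\tau\les H^d$ and $D_0:=\det B_0\sim\tau^d$.

\emph{Step 3: the index.} We have $\Gamma=\{h\in\Z^d:B_0h\in q_0\Z^d\}$. Comparing covolumes gives $D_0D\ge q_0^d$. Write $q_0=gq$ with $g=\gcd(q_0,D_0)$. If $h\in\Gamma$, then $D_0h\in q_0\Z^d$, and so $h\in q\Z^d$. Thus $D\ge q^d$. Together, these bounds give
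\[
D^{1/d}\gtrsim qm,\qquad m=\max\{1,g/\tau\}.
\]
By \eqref{eq:height}, some $j$ satisfies
\[
1+N^2\Big|t-\frac{\tau_j}g\,\frac bq\Big|\les\frac H{qm}.
\]
Moreover, $|b|\les q_0/\tau\le qm$. Hence $t$ belongs to \eqref{eq:arcs} with $\vt=\tau_j/g$. There are $d$ choices of $j$ and $O_\ep(H^\ep)$ divisors $g$ of $D_0$.
\end{proof}

\begin{lem}\label{lem:conv}
Let $p>2$ and $\ep>0$. If $c$ is small enough, then
\[
\norm{1_{\mathcal M_H}*f}_{L^p(\R)}\les H^{\frac2p+\ep}N^{-\frac4p}\norm f_{L^{p'}(\R)}.
\]
\end{lem}

\begin{proof}
It suffices to treat one set \eqref{eq:arcs}. Choose a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-C,C]$ and $\operatorname{supp}\widehat\phi\subset[-\frac12,\frac12]$. The indicator of the set is majorized by
\[
\Phi(t)=\sum_{q\le CH/m}\sum_{b\in\Z}\phi\Big(\frac b{qm}\Big)\phi\Big(\frac{N^2qm}H\Big(t-\vt\frac bq\Big)\Big).
\]
By Poisson summation in $b$,
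\[
|\widehat\Phi(\omega)|\le\frac H{N^2}\sum_{q\le CH/m}\Big|\widehat\phi\Big(\frac{H\omega}{N^2qm}\Big)\Big|\sum_{n\in\Z}|\widehat\phi(m(\vt\omega-qn))|.
\]
This vanishes unless $|\omega|\les N^2$. It is at most a constant times $HN^{-2}$ times the number of $q\le CH$ dividing the integer nearest to $\vt\omega$. For an integer $k\ge2$, expanding the $k$th power gives
\[
\norm{\widehat\Phi}_k^k\les\Big(\frac H{N^2}\Big)^k\sum_{q_1,\dots,q_k\le CH}\Big(\frac1\vt+\frac{N^2}{\operatorname{lcm}(q_1,\dots,q_k)}\Big)\les_{k,\ep'}\Big(\frac H{N^2}\Big)^kN^2H^{\ep'}
\]
for any $\ep'>0$. Here we used the divisor bound and $H^{k+1}\le N^2$.

Let $\rho=2k/(k-1)$. By the Hausdorff--Young inequality, convolution with $\Phi$ maps $L^{\rho'}$ to $L^\rho$ with norm $O(H^{1+\ep'}N^{-4/\rho})$. Convolution with an indicator maps $L^1$ to $L^\infty$ with norm at most one. Interpolate, taking $k$ large and $\ep'$ small.
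\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Strichartz}]
By Galilean invariance, we may center the ball at the origin. We first treat tori, using the level set argument of \cite{Bo,KV16}. Let $c_k=0$ for $|k|>N$ and $\sum|c_k|^2=1$. The discrete restriction theorem \cite[Theorem 2.2]{BD}, applied to the points $(k/N,k\cdot Qk/2N^2)$, gives
\begin{equation}\label{eq:BD}
\norm u_{L^{p_c}([0,1]\times\R^d/\Z^d)}\les_\ep N^\ep.
\end{equation}

Fix $p_1\in(p_c,p)$. Let $F=\{|u|>\lambda\}\subset[0,1]\times\R^d/\Z^d$ and $g=1_Fu/|u|$. By Cauchy--Schwarz, $\lambda^2|F|^2\le\jp{K_N*g,g}$. Spatial convolution with $K_N(t)$ maps $L^{p_1'}$ to $L^{p_1}$ with norm $O((N^d\varphi(t))^{1-2/p_1})$. We decompose dyadically according to $\varphi(t)\sim H^{-d/2}$ and apply Lemma \ref{lem:conv} with $\ep<\sigma(p_1)$. This gives
\[
\lambda^2|F|^2\les N^{2\sigma(p_1)}\sum_{H\le N^c}H^{\ep-\sigma(p_1)}|F|^{2/p_1'}+N^{d-cd/2}|F|^2.
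\]
Hence $|F|\les N^{p_1\sigma(p_1)}\lambda^{-p_1}$ for $\lambda\ge\lambda_0:=CN^{d/2-cd/4}$. Since $|u|\les N^{d/2}$, the set $\{|u|>\lambda_0\}$ contributes $O(N^{p\sigma(p)})$ to $\norm u_p^p$. By \eqref{eq:BD}, its complement contributes $O(\lambda_0^{p-p_c}N^\ep)$, which is also $O(N^{p\sigma(p)})$ for small $\ep$.

If $\Lambda$ has smaller rank, choose a lattice $\Lambda'$ in the orthogonal complement of its span. For $\theta$ in a bounded fundamental domain of the dual of $\Lambda'$, put
\[
u^\theta(t,x)=\sum_{\gamma\in\Lambda'}e(-\theta\cdot\gamma)u(t,x+\gamma).
\]
Each $u^\theta$ is a Galilean transform of a free wave on $\R^d/(\Lambda\oplus\Lambda')$ with frequencies $O(N)$. By Parseval's identity, $\sum_\gamma|u(t,x+\gamma)|^p\les(\int|u^\theta(t,x)|^2d\theta)^{p/2}$. Minkowski's inequality and the torus case finish the proof.
\end{proof}

\begin{cor}\label{cor:Strichartz}
Let $p>p_c$, $|I|\le1$, and $R\ge1$. If $\Sigma\subset\Z^d$ lies in a ball of radius $R$ and $u=\Pi_\Sigma u\in Y^0(I)$, then
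\begin{align}
\norm u_p&\les R^{\sigma(p)}(R^{-d}\#\Sigma)^\delta\norm u_{Y^0},\label{eq:Str}\\
\norm{u(t)-e^{i\tau\De}u(t-\tau)}_p&\les R^{\sigma(p)}(|\tau|R^2)^{1/p}\norm u_{Y^0}.\label{eq:mod}
\end{align}
\end{cor}

\begin{proof}
For \eqref{eq:Str}, use Theorem \ref{thm:Strichartz} and Lemma \ref{lem:Y}(3) with an exponent in $(p_c,p)$. Then interpolate with $\norm u_\infty\les(\#\Sigma)^{1/2}\norm u_{Y^0}$. For \eqref{eq:mod}, use Lemma \ref{lem:Y}(4) and Bernstein's inequality.
\end{proof}

By the Littlewood--Paley inequality, we also have $\norm u_{S(I)}\les\norm u_{Y^1(I)}$.

\section{Nonlinear estimates and an inverse embedding property}\label{sec:nonlinear}

In this section, all functions vanish outside a time interval $I$ with $|I|\le1$.

\subsection{Multiplication by a potential}
Fix the exponents
\[
s=\frac\beta4,\qquad\frac{d+2}r=2+s,\qquad\sigma(p)=\frac s2.
\]
They satisfy $r>2$, $p>p_c$, and $\frac1r+\frac2p=1$. Define
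\[
\norm V_\cV=\norm V_r+\sup_{(\tau,y)\ne0}\frac{\norm{V(\cdot+\tau,\cdot+y)-V}_r}{(|\tau|^{1/2}+|y|)^s}.
\]
Then $\norm{V_R}_r+\norm{V_{>R}}_r\les R^{-s}\norm V_\cV$.

The next lemma combines the cube and strip decompositions of \cite{HTT11} with the use of time regularity in \cite{KK}.

\begin{lem}\label{lem:bilinear}
If $R\le N/C_0$ and $N/8\le N'\le8N$, then
\[
\Big|\iint V_Rw_{N'}^\pm\overline{z_N}\Big|\les\big(R^{-\delta}+(R/N)^\delta\big)\norm V_\cV\norm{w_{N'}}_{Y^0}\norm{z_N}_{Y^0}.
\]
For other $N'$, the integral vanishes.
\end{lem}

\begin{proof}
The last statement follows from the Fourier supports. Partition $\Z^d$ into cubes of side $R$. Each cube for $w_{N'}$ interacts with $O(1)$ cubes for $z_N$, and conversely. By Cauchy--Schwarz, it suffices to treat functions $w,z$ of unit $Y^0$ norm, each with frequencies in one such cube at distance $\sim N$ from the origin. We also normalize $\norm V_\cV=1$.

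Put $L=R^{3/2}N^{1/2}$. Choose a Schwartz function $\phi$ on $\R$ with integral one and Fourier support in $[-1,1]$. Define
\[
V^\flat(t)=\int L\phi(L\tau)V_R(t-\tau)d\tau,\qquad w^\flat(t)=\int L\phi(L\tau)e^{i\tau\De}w(t-\tau)d\tau,
\]
and define $z^\flat$ like $w^\flat$. The function $e^{i\tau\De}w(t-\tau)$ has the same $Y^0$ norm as $w$ and is supported in a translate of $I$. Thus \eqref{eq:Str} applies to $w^\flat$, $z^\flat$, and their projections. By the definition of $\cV$ and \eqref{eq:mod},
\[
\norm{V_R-V^\flat}_r\les R^{-s}(R^2/L)^{s/2},\qquad\norm{w-w^\flat}_p+\norm{z-z^\flat}_p\les R^{s/2}(R^2/L)^{1/p}.
\]
Since $R^2/L=(R/N)^{1/2}$, replacing $V_R,w,z$ by $V^\flat,w^\flat,z^\flat$ costs $O((R/N)^\delta)$.

The time frequencies of $V^\flat$ are at most $L$. The spacetime frequencies of $w^\flat$ and $z^\flat$ satisfy $|\omega+|\xi|^2|\le L$. In $\iint V^\flat\overline{w^\flat}\,\overline{z^\flat}$, the spatial frequencies must therefore satisfy $|\xi|^2+|\xi'|^2\le3L\ll N^2$. So this integral vanishes.

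In $\iint V^\flat w^\flat\overline{z^\flat}$, they satisfy $||\xi|-|\xi'||\les L/N$. Put $\lambda=\max\{1,L/N\}$ and divide the two cubes into shells $\{k:j\lambda\le|k|<(j+1)\lambda\}$. Each shell interacts with $O(1)$ others. It contains $O(\lambda R^{d-1})$ points of a cube, because one coordinate has size $\sim N$ throughout that cube. By \eqref{eq:Str} and Cauchy--Schwarz, the integral is $O((\lambda/R)^\delta)$. Finally, $\lambda/R\le R^{-1}+(R/N)^{1/2}$.
\end{proof}

\begin{prop}\label{prop:potential}
We have
\begin{equation}\label{eq:potential}
\norm{Vw^\pm}_{\cF^0(I)}\les\norm V_\cV\norm w_{Y^0}.
\end{equation}
If $\norm z_{Y^0}\le1$ and $K$ is dyadic with $C_0\le K\le N^{1/2}$, then
\begin{equation}\label{eq:refined}
\Big|\iint Vw^\pm\overline{z_N}\Big|\les\norm V_\cV\norm w_{Y^0}\Big(K^{-\delta}+|I|^{\frac1{r'}}K^{\frac dr}+K^s\big(N^{-\frac d2}\norm z_\infty\big)^\delta\Big).
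\end{equation}
\end{prop}

\begin{proof}
For any dyadic $K\ge C_0$, H\"older's inequality and \eqref{eq:Str} give
\begin{equation}\label{eq:high}
\Big|\iint V_{>N/K}w_{N'}^\pm\overline{z_N}\Big|\les K^s\min\Big\{\frac N{N'},\frac{N'}N\Big\}^{\frac s2}\norm V_\cV\norm{w_{N'}}_{Y^0}N^{-\frac s2}\norm{z_N}_p.
\end{equation}
Here, when $N'\ge C_0N$, we first replace $V_{>N/K}$ by $V_{>N'/C_0}$, which does not change the integral.

For \eqref{eq:potential}, sum \eqref{eq:high} with $K=C_0$ by Schur's test. The remaining part $V_{\le N/C_0}$ is covered by Lemma \ref{lem:bilinear}, since
\[
\sum_{1\le R\le N}\big(R^{-\delta}+(R/N)^\delta\big)\les1.
\]
For \eqref{eq:refined}, use $\norm{V_{\le K}}_{L^1L^\infty}\les|I|^{1/r'}K^{d/r}\norm V_r$ for the low frequencies. Use Lemma \ref{lem:bilinear} for $K<R\le N/K$, and \eqref{eq:high} for the rest. In the last term, interpolate $\norm{z_N}_p$ between $L^\infty$ and an exponent in $(p_c,p)$.
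\end{proof}

\subsection{The nonlinearity}
For $0<\gamma<1$, define $q_\gamma\in(p_c,p_*)$ and $r_\gamma$ by
\[
\frac{d+2}{q_\gamma}=\frac{d-2}2+\gamma,\qquad\frac{d+2}{r_\gamma}=2+\beta\gamma.
\]
Then $r_{1/4}=r$, $\frac1{r_\gamma}=\frac\beta{q_\gamma}+\frac{a-\beta}{p_*}$, and $\norm{u_N}_{q_\gamma}\les N^{-\gamma}\norm{u_N}_{Y^1}$.

\begin{lem}\label{lem:composition}
Let $G\in\{G_0,G_1,G_2\}$ and $u\in Y^1(I)$. Then
\begin{align}
\norm{G(u)}_\cV+\sup_NN^{\frac9{4d}}\norm{P_{>N}G(u)}_{r_{3/4}}&\les\norm u_S^{a-\beta}\norm u_{Y^1}^\beta,\label{eq:composition}\\
\norm{\cN(u)}_{\cF^1}&\les\norm u_S^{a-\beta}\norm u_{Y^1}^{1+\beta}.\label{eq:nonlinear}
\end{align}
If $u_n$ is bounded in $Y^1$ and $u_n\to u$ in $Y^0$, then for every $w\in Y^0$,
\begin{equation}\label{eq:continuity}
\norm{(G(u_n)-G(u))w^\pm}_{\cF^0}\to0.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Holder} and H\"older's inequality,
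\begin{equation}\label{eq:difference}
\norm{G(u)-G(u')}_{r_\gamma}\les\norm{u-u'}_{q_\gamma}^\beta(\norm u_S+\norm{u'}_S)^{a-\beta}.
\end{equation}
Summing the bounds for $u_N$, we obtain $\norm u_{q_\gamma}\les\norm u_{Y^1}$ and
\[
\norm{u(\cdot,\cdot+y)-u}_{q_\gamma}\les\sum_N\min\{1,N|y|\}N^{-\gamma}\norm u_{Y^1}\les|y|^\gamma\norm u_{Y^1}.
\]
The multiplier $e^{i\tau\De}-1$ is $O(|\tau|N^2)$ at frequency $N$. Together with \eqref{eq:mod}, this gives, for $\gamma=1/4$,
\[
\norm{u(\cdot+\tau)-u}_{q_\gamma}\les\sum_N\min\{1,|\tau|N^2\}^{1/q_\gamma}N^{-\gamma}\norm u_{Y^1}\les|\tau|^{\gamma/2}\norm u_{Y^1},
\]
because $2/q_{1/4}\ge3/10>1/4$. Now apply \eqref{eq:difference} with $u'=0$ and with translates of $u$. This proves \eqref{eq:composition}. Then \eqref{eq:nonlinear} follows from \eqref{eq:linearize} and \eqref{eq:potential}.

For \eqref{eq:continuity}, by \eqref{eq:potential} we may replace $w$ by $w_{\le K}$. Since $r>2$,
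\begin{equation}\label{eq:low}
\norm{Vw_{\le K}^\pm}_{\cF^0}\le\norm{Vw_{\le K}^\pm}_{L^1L^2}\les|I|^{1/r'}K^{d/r}\norm V_r\norm w_{Y^0}.
\end{equation}
Dominated convergence over the dyadic pieces gives $u_n\to u$ in $L^{q_{1/4}}$. Hence $G(u_n)\to G(u)$ in $L^r$ by \eqref{eq:difference}.
\end{proof}

\subsection{An inverse embedding}

\begin{defn}
A function $u$ is \emph{$\eta$-diffuse} on $I$ if
\[
\norm{u_N}_{L^\infty(I\times\M)}\le\eta N^{\frac{d-2}2}\qquad\text{for all $N$ with }N^2|I|\ge\eta.
\]
\end{defn}

This property passes to subintervals. The following is a spacetime form of the refined Sobolev inequality, with the usual level set proof.

\begin{lem}\label{lem:inverse}
If $0<\eta\le1$ and $u\in Y^1(I)$ is $\eta$-diffuse, then $\norm u_{S(I)}\les\eta^\delta(1+\norm u_{Y^1(I)})$.
\end{lem}

\begin{proof}
Bernstein's inequality gives $\norm{u_N}_S\les(N^2|I|)^{1/p_*}\norm u_{Y^1}$. So the pieces with $N^2|I|<\eta$ contribute $O(\eta^{1/p_*}\norm u_{Y^1})$.

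Let $f$ be the sum of the other pieces. For $K\in2^\Z$, let $f^K$ be the sum of those with $N>K$. Then $|f-f^K|\le C\eta K^{\frac{d-2}2}$. Thus $|f|>2C\eta K^{\frac{d-2}2}$ implies $|f^K|>C\eta K^{\frac{d-2}2}$. With $q=q_{1/2}>2$, Chebyshev's inequality gives
\begin{align*}
\norm f_{p_*}^{p_*}&\les\eta^{p_*-q}\sum_KK^{q/2}\norm{f^K}_q^q\\
&\les\eta^{p_*-q}\sum_K\Big(\sum_{N>K}(K/N)^{1/2}\norm{u_N}_{Y^1}\Big)^q\les\eta^{p_*-q}\norm u_{Y^1}^q.\qedhere
\end{align*}
\end{proof}

\section{Weak solutions and local well-posedness}\label{sec:local}

\subsection{A regularity criterion}

\begin{prop}\label{prop:regularity}
For every $A\ge1$ there is $\eta=\eta(A)>0$ with the following property. Let $v$ be a weak solution on $J$, for either sign, with $|J|\le1$ and $\norm v_{L^\infty H^1}\le A$. Assume that $v$ is $\eta$-diffuse on $J$, or that $\norm v_{S(J)}\le\eta$. Then $\norm v_{Y^1(J)}\les A$.
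\end{prop}

\begin{proof}
For $L>0$, define
\[
X(L)=\sup\big\{\norm{v_{\le K}}_{Y^1(I)}:K\ge1\text{ dyadic},\ I\subset J\text{ an interval},\ |I|\le LK^{-2}\big\}.
\]
We have $(i\partial_t+\De)v_{\le K}=P_{\le K}\cN(v)$ and
\[
\norm{P_{\le K}\cN(v)}_{L^\infty H^1}\les K^2\norm{\cN(v)}_{L^\infty H^{-1}}\les K^2A^{1+a}.
\]
By Lemma \ref{lem:Y}(2) and by splitting intervals in half,
\begin{equation}\label{eq:apriori}
X(L)\le C_1A+CLA^{1+a},\qquad X(2L)\le2X(L).
\end{equation}
We claim that, with constants independent of $L$,
\begin{equation}\label{eq:bootstrap}
X(L)\le C_1A+C\eta^\delta(1+X(L))^{1+a}.
\end{equation}

Write $X=X(L)$. If $|I'|\le LN^{-2}$, then either hypothesis gives
\[
\norm{v_{\le N}}_{S(I')}\le\ep:=C\eta^\delta(1+X).
\]
In the diffuse case, this is Lemma \ref{lem:inverse} applied to $v_{\le N}$, which is $C\eta$-diffuse.

Fix $K$ and $I$ with $|I|\le LK^{-2}$. In $L^1(I;L^{\frac{2d}{d+2}})$ we have
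\[
\cN(v)=\cN(v_{\le C_0K})+\sum_{N>C_0K}\big(\cN(v_{\le N})-\cN(v_{\le N/2})\big).
\]
Split $I$ into $C_0^2$ equal intervals. By \eqref{eq:nonlinear}, the first term has $\cF^1(I)$ norm $O(\ep^{a-\beta}X^{1+\beta})$.

By \eqref{eq:linearize}, the $N$th term of the sum is an average of terms $G(v_{\le N/2}+\vt v_N)v_N^\pm$. After applying $P_{\le K}$, we may replace such a term by
\[
f^N=\big(P_{>N/C_0}G(v_{\le N/2}+\vt v_N)\big)v_N^\pm.
\]
Define $q$ and $\ell$ by $\sigma(q)=\frac1{8d}$ and $\frac1{\ell'}=\frac1{r_{3/4}}+\frac1q$. Then
\[
\sigma(\ell)=\frac9{4d}-\frac1{8d}>\frac2d=\sigma(2^*),\qquad\text{so}\qquad2^*<\ell<\infty.
\]
Split $I$ into $(N/K)^2$ intervals $I'$ of length at most $LN^{-2}$. On each of them, \eqref{eq:composition} and \eqref{eq:Str} give
\[
\norm{f^N}_{L^{\ell'}(I'\times\M)}\les N^{-1-\sigma(\ell)}\ep^{a-\beta}X^{1+\beta}.
\]
We sum the $\ell'$th powers over $I'$ and use the dual of \eqref{eq:Str}:
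\begin{align*}
\norm{P_{\le K}f^N}_{\cF^1(I)}&\les K^{1+\sigma(\ell)}(N/K)^{2/\ell'}N^{-1-\sigma(\ell)}\ep^{a-\beta}X^{1+\beta}\\
&=(K/N)^{\frac{d-2}2-\frac d\ell}\ep^{a-\beta}X^{1+\beta}.
\end{align*}
The exponent is positive because $\ell>2^*$. Summing over $N$ proves \eqref{eq:bootstrap}.

Choose $\eta$ so that $C\eta^\delta(1+4C_1A)^{1+a}\le C_1A$. By \eqref{eq:apriori}, $X(L)\le2C_1A$ for small $L$. If this bound holds at $L$, then $X(2L)\le4C_1A$, and \eqref{eq:bootstrap} improves this to $X(2L)\le2C_1A$. Hence it holds for all $L$. Taking $L=K^2$ and $I=J$, and letting $K\to\infty$, proves the proposition.
\end{proof}

For $d=3,4$, a criterion of the following type is due to Chen and Holmer \cite{CH19,CH22}.

\begin{cor}\label{cor:regularity}
For $A\ge1$ there is $\eta'(A)>0$ such that a weak solution with $\norm v_{L^\infty H^1}\le A$ and
\[
\limsup_{t\to t_0}\norm{\na v(t)-\na v(t_0)}_2\le\eta'
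\]
belongs to $Y^1$ on a neighborhood of $t_0$ in its interval of definition.
\end{cor}

\begin{proof}
Choose $N_0\ge2$ such that $\norm{\na v_N(t_0)}_2\le\eta'$ for $N\ge N_0$. By Bernstein's inequality, $\norm{v_N(t)}_\infty\les\eta'N^{\frac{d-2}2}$ for these $N$ and for $t$ near $t_0$. If $\eta'$ is small, $v$ is therefore $\eta(A)$-diffuse on a neighborhood of length less than $\eta(A)N_0^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:LWP}}

\emph{Uniqueness.} By Corollary \ref{cor:regularity}, solutions $u,u'\in C^0H^1$ are locally in $Y^1$. On a short interval $I\ni t_0$, their $S$ norms are as small as we wish. Then \eqref{eq:linearize}, \eqref{eq:potential}, and \eqref{eq:composition} give
\begin{equation}\label{eq:L2}
\norm{u-u'}_{Y^0(I)}\le C\norm{u(t_0)-u'(t_0)}_2+\tfrac12\norm{u-u'}_{Y^0(I)}.
\end{equation}
Uniqueness follows.

\emph{Existence.} We use Kato's method of contracting in a weaker metric. Let $\norm{u_0}_{H^1}\le A$, let $\ep=\ep(A)$ be small, and choose $K$ with $\norm{P_{>K}u_0}_{H^1}\le\ep$. For $I=[-T,T]$, the set
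\[
\mathcal X=\{u\in C^0(I;H^1):\norm{u-e^{it\De}u_0}_{Y^1(I)}\le\ep\}
\]
is complete in the $Y^0(I)$ metric. If $T=T(A,K)$ is small, all $u\in\mathcal X$ satisfy $\norm u_{S(I)}\les\ep$, so that $\norm{G_j(u)}_\cV\les\ep^{a-\beta}A^\beta$.

In the linear factors of \eqref{eq:linearize}, write $u=u_{\le K}+u_{>K}$, and note that $\norm{u_{>K}}_{Y^1}\les\ep$. By \eqref{eq:potential} and \eqref{eq:low},
\[
\norm{\cN(u)}_{\cF^1(I)}\les\ep^{a-\beta}A^\beta\big(\ep+T^{1/r'}K^{d/r}A\big).
\]
Thus the Duhamel map preserves $\mathcal X$ for small $\ep$ and $T$. It is a contraction by the estimate used in \eqref{eq:L2}.

\emph{Continuous dependence.} The time $T$ can be chosen uniformly for data near $u_0$. If the data of $u_n$ converge to $u_0$ in $H^1$, then $u_n\to u$ in $Y^0(I)$ by \eqref{eq:L2}. Also,
\[
\norm{\na(u_n-u)}_{Y^0}\le o(1)+\tfrac12\norm{\na(u_n-u)}_{Y^0}+C\sum_{j=1,2}\norm{(G_j(u_n)-G_j(u))\na u^\pm}_{\cF^0}.
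\]
So $u_n\to u$ in $Y^1(I)$ by \eqref{eq:continuity}. Iteration covers any compact part of the lifespan.

\emph{Conservation laws.} Mass is conserved since $u\in C^0H^1\cap C^1H^{-1}$. For the energy, we have
\[
\frac d{dt}E(u_{\le K})=\operatorname{Re}\big\langle\cN(u_{\le K})-P_{\le K}\cN(u),\,i\De u_{\le K}-iP_{\le K}\cN(u)\big\rangle.
\]
As $K\to\infty$, $u_{\le K}\to u$ in $Y^1$. Hence $\cN(u_{\le K})$ and $P_{\le K}\cN(u)$ tend to $\cN(u)$ in $L^2_{t,x}$, and the pairing with $P_{\le K}\cN(u)$ vanishes in the limit. The time integral of the other pairing is bounded by
\[
\norm{\cN(u_{\le K})-\cN(u)}_{\cF^1}\norm{u_{\le K}}_{Y^1}+\norm{\cN(u)}_{\cF^1}\norm{P_{>K}u_{\le K}}_{Y^1}.
\]
This tends to zero by \eqref{eq:potential} and \eqref{eq:continuity}.\qed

\begin{rem}\label{rem:blowup}
Suppose a solution on $[0,T)$, $T<\infty$, is bounded in $H^1$ and lies in $S([0,T))$. It extends as a weak solution to $[0,T]$. By Proposition \ref{prop:regularity}, it is continuous in $H^1$ at $T$, and so it continues past $T$.
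\end{rem}

\section{Global well-posedness}\label{sec:global}

\subsection{Frames and weak scattering}
A \emph{frame} is a sequence $(N_n,t_n,x_n)$ with dyadic $N_n\to\infty$, $t_n\to0$, and $x_n\in\R^d$. We write
\[
\iota_nu(t,x)=N_n^{1-\frac d2}u(t_n+N_n^{-2}t,\,x_n+N_n^{-1}x).
\]
Two frames are \emph{equivalent} if
\[
|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_n\operatorname{dist}(x_n-x_n',\Lambda)
\]
is bounded, and \emph{orthogonal} if it tends to infinity. A \emph{bubble} of a bounded set $\cK\subset H^1(\M)$ is an $L^2_{\rm loc}(\R^d)$ limit of functions $N_n^{1-d/2}f_n(x_n+\cdot/N_n)$, where $f_n\in\cK$ and $N_n\to\infty$. Bubbles belong to $\dot H^1(\R^d)$.

Let $u_n\in C^0H^1$ be solutions on $I_n=[0,T_n]$, with $T_n\to0$ and $\norm{u_n}_{L^\infty H^1}\le A$. As in \cite{Kwak}, we continue them as free waves outside $I_n$. Take a frame with $t_n\in I_n$. On every ball, $\iota_nu_n$ is bounded in $L^\infty H^1$, and its time derivative is bounded in $L^\infty H^{-1}$. Passing to a subsequence, we obtain
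\[
\iota_nu_n\to U,\qquad\iota_n(e^{it\De}u_n(0))\to U_{\rm lin}
\]
locally uniformly in time with values in $L^q_{\rm loc}$, for all $q<2^*$. The bounds on unit balls are uniform in the center, so pairings with Schwartz functions converge too. Both limits are bounded in $\dot H^1$. The function $U_{\rm lin}$ is a free wave, and $U$ solves the Euclidean equation on the limit of the rescaled intervals $I_n$.

Let $\mathcal T$ be the set of $\psi:\R^d\to\C^d$ with $\widehat\psi\in C_c^\infty(\R^d\setminus\{0\})$. For $\psi\in\mathcal T$, put $\Psi=e^{it\De}\psi$ and define a free wave on $\M$ by
\[
z_n(t,x)=N_n^{d/2}\sum_{\gamma\in\Lambda}\Psi\big(N_n^2(t-t_n),N_n(x-x_n+\gamma)\big).
\]
It has frequencies $\sim_\psi N_n$. Unfolding the sum shows that, for $t'=t_n+N_n^{-2}t$,
\begin{equation}\label{eq:unfold}
\jp{\na u(t'),z_n(t')}_{L^2(\M)}=\jp{\na\iota_nu(t),\Psi(t)}_{L^2(\R^d)}.
\end{equation}
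The first part of the next lemma is a version of the extinction lemma of \cite{IP}.

\begin{lem}\label{lem:waves}
We have
\begin{equation}\label{eq:extinction}
N_n^{-d/2}\norm{z_n(t_n+\tau)}_\infty\les_\psi\jp{N_n^2\tau}^{-d/2}+(N_n^{-2}+|\tau|)^{d/2}.
\end{equation}
Moreover, $\norm{z_n(0)}_2\to\norm\psi_2$. If $z_n'$ is associated with $\psi'\in\mathcal T$ and an orthogonal frame, then $\jp{z_n(0),z_n'(0)}\to0$.
\end{lem}

\begin{proof}
Stationary phase gives $|\Psi(t,x)|\les\jp t^{-d/2}(1+|x|/\jp t)^{-d-1}$. The sum over the translates by $N_n\Lambda$ is therefore $O(\jp t^{-d/2}(1+\jp t/N_n)^d)$, which gives \eqref{eq:extinction}.

If $|\log(N_n/N_n')|$ is large, the Fourier supports of $z_n$ and $z_n'$ are disjoint. Otherwise we may assume that $N_n/N_n'$ is constant. Then
\[
\jp{z_n(0),z_n'(0)}=\sum_{\gamma\in\Lambda}\widetilde\Psi\big(N_n^2(t_n'-t_n),N_n(x_n'-x_n+\gamma)\big)
\]
for a scalar free wave $\widetilde\Psi$ with the same decay. If $N_n^2|t_n-t_n'|\to\infty$, this tends to zero by the bound just proved, since $t_n-t_n'\to0$. If the time separation stays bounded, it tends to zero by spatial decay. When $z_n'=z_n$, the sum tends to $\widetilde\Psi(0,0)=\norm\psi_2^2$.
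\end{proof}

\begin{lem}\label{lem:scatter}
Assume that $\sup_n\norm{u_n}_{Y^1([0,t_n])}<\infty$. There are constants $\ep_d,C_d>0$, depending only on $d$, such that $\norm{\na U_{\rm lin}(0)}_2\le\ep_d$ implies
\[
\norm{\na U(0)}_2\le C_d\norm{\na U_{\rm lin}(0)}_2.
\]
\end{lem}

\begin{proof}
We may assume that $N_n^2t_n\to T\in[0,\infty]$. By Fatou's lemma, $U\in S((-T,0])$, so Lemma \ref{lem:Euclid} applies. We claim that
\begin{equation}\label{eq:Duhamel}
\na U(t)=\na U_{\rm lin}(t)-i\int_{-T}^te^{i(t-\tau)\De}\na\cN(U(\tau))d\tau,\qquad-T<t\le0.
\end{equation}
If $T<\infty$, this follows from $U(-T)=U_{\rm lin}(-T)$. That identity also settles the lemma when $T=0$.

Let $T=\infty$, and fix $\psi\in\mathcal T$ and $t<0$. By \eqref{eq:unfold},
\[
\jp{\na(U-U_{\rm lin})(t),\Psi(t)}=-i\lim_{n\to\infty}\int_0^{t_n+N_n^{-2}t}\jp{\na\cN(u_n),z_n}d\tau.
\]
The interval of integration has length $o(1)$. We apply \eqref{eq:refined} to the boundedly many dyadic pieces of $z_n$, using \eqref{eq:linearize}, \eqref{eq:composition}, and \eqref{eq:extinction}. For every dyadic $K\ge C_0$, the limit is $O(K^{-\delta}+K^s\jp t^{-\delta})$, with a constant independent of $K$ and $t$. Hence it tends to zero as $t\to-\infty$. Since $\mathcal T$ is dense in $L^2$ and $\na\cN(U)\in L^{p_c'}$, \eqref{eq:Duhamel} follows.

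Let $y(t)=\norm U_{S((-T,t])}+\norm{\na U}_{L^{p_c}((-T,t]\times\R^d)}$. This function is continuous and tends to zero at $-T$. By \eqref{eq:Duhamel} and the Euclidean Strichartz estimates,
\[
y(t)+\norm{\na U(t)}_2\les_d\norm{\na U_{\rm lin}(0)}_2+y(t)^{1+a}.
\]
A continuity argument completes the proof.
\end{proof}

\subsection{Uniform spacetime bounds}

\begin{prop}\label{prop:main}
Fix either sign. Let $\cK\subset H^1(\M)$ be a bounded set all of whose bubbles scatter. Then $\norm u_{S(I)}\le C(\cK)$ for every solution $u\in C^0(I;H^1)$ with values in $\cK$, where $I$ is compact and $|I|\le1$.
\end{prop}

\begin{proof}
Let $A\ge1$ bound $\cK$, and suppose that the conclusion fails. By subdividing intervals, we find solutions $u_n$ with values in $\cK$ on $I_n=[0,T_n]$ such that $T_n\to0$ and $\norm{u_n}_{S(I_n)}\to\infty$.

Starting from $0$, choose consecutive intervals $I_{n,1},I_{n,2},\dots$ with $\norm{u_n}_{S(I_{n,j})}=\eta(A)$. For each $j$, these exist when $n$ is large. By Proposition \ref{prop:regularity}, $\norm{u_n}_{Y^1(I_{n,j})}\les A$. By Lemma \ref{lem:inverse}, there is $\eta_1=\eta_1(A)>0$ such that $u_n$ is not $\eta_1$-diffuse on $I_{n,j}$. Thus there are $N_{n,j}$, $t_{n,j}\in I_{n,j}$, and $x_{n,j}$ with
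\begin{equation}\label{eq:bubble}
N_{n,j}^2|I_{n,j}|\ge\eta_1,\qquad|P_{N_{n,j}}u_n(t_{n,j},x_{n,j})|\ge\eta_1N_{n,j}^{\frac{d-2}2}.
\end{equation}
For each $j$, these parameters form a frame. After a diagonal extraction, any two of the frames are equivalent or orthogonal, and each has limits $U^j$ and $U^j_{\rm lin}$.

\emph{Step 1: there are finitely many equivalence classes.} By \eqref{eq:bubble}, $|\dot P_1U^j(0,0)|\ge\eta_1$, so $\norm{\na U^j(0)}_2\gtrsim\eta_1$. Since $\norm{u_n}_{Y^1([0,t_{n,j}])}\les jA$, Lemma \ref{lem:scatter} gives $\norm{\na U^j_{\rm lin}(0)}_2\ge2c_1$, with $c_1>0$ independent of $j$.

Choose $\psi^j\in\mathcal T$ with $\norm{\psi^j}_2=1$ and $|\jp{\na U^j_{\rm lin}(0),\psi^j}|\ge c_1$. By \eqref{eq:unfold} and the unitarity of $e^{it\De}$, the associated waves satisfy
\[
\lim_n|\jp{\na u_n(0),z_{n,j}(0)}|\ge c_1.
\]
For pairwise orthogonal frames, these waves are asymptotically orthonormal by Lemma \ref{lem:waves}. By Bessel's inequality, there are at most $A^2/c_1^2$ classes.

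\emph{Step 2: each class is finite.} Fix $j_0$ and rescale by its frame. Put $U=U^{j_0}$. Since $U(0)$ is a bubble of $\cK$, it generates a global solution $\widetilde U\in S(\R)$.

For each $j$ in the class of $j_0$, choose a closed subinterval of $I_{n,j}$ that contains $t_{n,j}$ and has length $\eta_1N_{n,j}^{-2}$. We pass to a further subsequence and choose suitable representatives of $x_{n,j}$ modulo $\Lambda$. Then the rescaled parameters converge to $(\nu_j,\tau_j,y_j)$, and the rescaled subintervals converge to intervals $J_j\ni\tau_j$ of length $\eta_1\nu_j^{-2}$. The $J_j$ have disjoint interiors.

On the convex hull of $J_{j_0}\cup J_j$, $U$ is a solution with finite $S$ norm. By Lemma \ref{lem:Euclid}, it equals $\widetilde U$ there. By \eqref{eq:bubble}, Bernstein's inequality, and the equation,
\[
|\dot P_{\nu_j}U(\tau_j,y_j)|\ge\eta_1\nu_j^{\frac{d-2}2},\qquad\nu_j|\na\dot P_{\nu_j}U|+|\partial_t\dot P_{\nu_j}U|\les_A\nu_j^{\frac{d+2}2}.
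\]
Hence $\norm{\widetilde U}_{S(J_j)}\gtrsim\norm{\dot P_{\nu_j}U}_{S(J_j)}\gtrsim_A1$. Since $\widetilde U\in S(\R)$, the class is finite.

The two steps are incompatible, because $j$ ranges over all positive integers.
\end{proof}

\subsection{Proof of Theorem \ref{thm:defocusing}}
Mass and energy confine the solution to a ball in $H^1$ whose radius depends only on $\norm{u_0}_{H^1}$. All bubbles of this ball scatter by Proposition \ref{prop:Euclid}. Proposition \ref{prop:main} and Remark \ref{rem:blowup} give global existence and the spacetime bound.

For uniqueness, we follow the argument of Chen, Holmer, and Shen \cite{CHS}, with Corollary \ref{cor:regularity} as the local input. Let $v$ be a weak solution on a compact interval $J\ni0$, with $\norm v_{L^\infty H^1}\le A$. Put $E^*=\sup_JE(v(t))$. By weak continuity and the lower semicontinuity of the potential energy, every $t_1\in J$ satisfies
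\begin{equation}\label{eq:defect}
\limsup_{t\to t_1}\norm{\na v(t)-\na v(t_1)}_2^2\le2\big(E^*-E(v(t_1))\big).
\end{equation}
Choose $t_0\in J$ with $2(E^*-E(v(t_0)))\le\eta'(A)^2$. Let $\tilde u\in C^0(\R;H^1)$ be the solution with $\tilde u(t_0)=v(t_0)$.

The set $\{t\in J:v(t)=\tilde u(t)\}$ is nonempty and closed. At any of its points $t_1$, conservation of energy for $\tilde u$ gives $E(v(t_1))=E(v(t_0))$. By \eqref{eq:defect} and Corollary \ref{cor:regularity}, $v$ is continuous in $H^1$ near $t_1$. So $v=\tilde u$ near $t_1$ by Proposition \ref{prop:LWP}. The set is therefore open, and equals $J$. In particular, $\tilde u(0)=u_0$, and hence $v=\tilde u=u$.\qed

\subsection{Proof of Theorem \ref{thm:focusing} and Corollary \ref{cor:explicit}}
We now take the focusing sign. Suppose that a bounded sequence $f_n\in H^1(\M)$ has the bubble $\phi$ with parameters $(N_n,x_n)$. For $h\in C_c^\infty(\R^d)$ and large $n$, regard $h_n=N_n^{\frac{d-2}2}h(N_n(\cdot-x_n))$ as a function on $\M$. Then
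\begin{equation}\label{eq:glue}
\norm{h_n}_2\to0,\qquad E(f_n+h_n)-E(f_n)\to E(\phi+h)-E(\phi).
\end{equation}
Indeed, the rescaled $f_n$ converge weakly in $H^1_{\rm loc}$ and strongly in $L^{2^*-1}_{\rm loc}$, and $|\zeta+h|^{2^*}-|\zeta|^{2^*}$ grows like $|\zeta|^{2^*-1}$. The convergence is uniform for $h$ in a bounded subset of a finite-dimensional subspace of $C_c^\infty$.

\begin{proof}[Proof of Theorem \ref{thm:focusing}(1)]
Let $A$ bound $\cC$ in $H^1$, and let $u_0\in\cC$. The solution stays in $\cK=\{f\in\cC:E(f)\le E(u_0)\}$. By Proposition \ref{prop:main} and Remark \ref{rem:blowup}, it suffices to show that every nonzero bubble $\phi$ of $\cK$ scatters. We claim that
\begin{equation}\label{eq:below}
\norm{\na\phi}_2^2>\norm\phi_{2^*}^{2^*}\qquad\text{and}\qquad E(\phi)<E(W).
\end{equation}
This implies $\norm{\na\phi}_2^2<dE(\phi)<dE(W)=\norm{\na W}_2^2$, so that Proposition \ref{prop:Euclid} applies.

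If the first inequality in \eqref{eq:below} fails, then $E(\lambda\phi)\le E(\phi)$ for all $\lambda\ge1$. If only the second fails, then $E(\lambda\phi)\le E(\phi)$ for $0\le\lambda\le1$, and $E(\lambda W)\le E(W)\le E(\phi)$ for all $\lambda\ge0$. In either case there is a path $\phi+h^\vt$, $0\le\vt\le1$, in the span of $\phi$ and $W$, such that
\[
h^0=0,\qquad\norm{\na(\phi+h^1)}_2>A,\qquad\max_\vt E(\phi+h^\vt)-E(\phi)<E_1-E(u_0).
\]
These properties persist when $\phi$ and $W$ are replaced, in the expression for $h^\vt$, by close $C_c^\infty$ approximations.

Let $f_n\in\cK$ generate $\phi$. Multiply $f_n+h^\vt_n$ by the positive constant that makes its mass $\mu$. By \eqref{eq:glue}, this constant tends to one uniformly in $\vt$. For large $n$, we obtain a path in $\Omega(\mu,E_1)$ that starts at $f_n$. By weak lower semicontinuity, its endpoint has gradient norm greater than $A$. This contradicts the choice of $A$.
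\end{proof}

Part (2) requires a description of the unbounded components.

\begin{lem}\label{lem:component}
Let $\M$ be a flat torus. There is $b=b(d)>0$ such that every unbounded path component of $\Omega(\mu,E_1)$ contains $\Omega(\mu,E_1-b)$.
\end{lem}

\begin{proof}
Fix $0\ne h\in C_c^\infty(\R^d)$ and let $b=\max_{\lambda\ge0}E(\lambda h)$.

\emph{Step 1: $\Omega(\mu,E_1-b)$ lies in one component.} Join two of its points by a path $f^\vt$, $0\le\vt\le1$, of functions of mass $\mu$. Choose $\lambda_1>0$ with $E(\lambda_1h)+\max_\vt E(f^\vt)<E_1$. A compact subset of $H^1$ has only the zero bubble. So \eqref{eq:glue} gives
\[
E(f^\vt+\lambda h_n)\to E(f^\vt)+E(\lambda h)
\]
uniformly for $0\le\vt\le1$ and $0\le\lambda\le\lambda_1$. Let $(\vt,\lambda)$ move along the segments
\[
(0,0)\to(0,\lambda_1)\to(1,\lambda_1)\to(1,0),
\]
and normalize the mass. For large $n$, this path stays in $\Omega(\mu,E_1)$.

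\emph{Step 2: every large $f\in\Omega(\mu,E_1)$ can be joined to $\Omega(\mu,E_1-b)$.} If $\norm{\na f}_2$ is large, then so is $P=\norm f_{2^*}^{2^*}$. Fix a small $\ep>0$ and put $\lambda^2=\mu/(\ep P)$. Take a smooth nonnegative partition of unity $\{\chi_k\}$ with bounded overlap, $|\na\chi_k|\les\lambda^{-1}$, and $|\operatorname{supp}\chi_k|\les\lambda^d$. By H\"older's inequality,
\[
m_k:=\mu^{-1}\int\chi_k|f|^2\les\mu^{-1}\lambda^2P^{1-2/d}=\ep^{-1}P^{-2/d}.
\]
For independent random signs $\ep_k$, let $\psi=\frac14\sum_k\ep_k(\chi_k-m_k)$. Since $\sum m_k=1$, we have
\[
|\psi|\le\tfrac12,\qquad\int\psi|f|^2=0,\qquad\int|\na\psi|^2|f|^2\les\ep P.
\]
At each point, some $\chi_k$ is bounded below by a fixed constant, while all $m_k$ are small for large $P$. Hence $\mathbb E\,\psi(x)^2\gtrsim1$. We fix signs for which $\int\psi^2|f|^{2^*}\gtrsim P$.

The functions $f^\vt=(1+\vt\psi)^{1/2}f$, $|\vt|\le1$, have mass $\mu$. They satisfy
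\[
|\na f^\vt|^2=(1+\vt\psi)|\na f|^2+\vt\na\psi\cdot\operatorname{Re}(\bar f\na f)+\frac{\vt^2|\na\psi|^2|f|^2}{4(1+\vt\psi)}.
\]
By the strict convexity of $y\mapsto y^{2^*/2}$ on $[\frac12,\frac32]$, there is $\ell\in\R$ such that
\[
E(f^\vt)\le E(f)+\ell\vt+\vt^2(C\ep-c)P,
\]
where $c,C>0$ do not depend on $\ep$ or $f$. Take $\ep<c/(2C)$, and let $\vt$ go from $0$ to $\pm1$ with $\ell\vt\le0$. The energy never exceeds $E(f)$, and it ends below $E_1-b$ if $P$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:focusing}(2)]
Write $\M=\prod_j\R/2\ell_j\Z$. There are smooth functions of mass $\mu$, odd in every variable, with arbitrarily negative energy. To obtain them, concentrate a bump in $\prod_j(0,\ell_j)$ at fixed mass and reflect it. By Lemma \ref{lem:component}, $\cC$ contains such a function $u_0$ with $E(u_0)<0$.

By uniqueness, the solution stays odd, so it vanishes on the hyperplanes $x_j\in\ell_j\Z$. Blow-up now follows from the virial argument of Kavian \cite{Ka}. We give a version valid at our regularity.

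Suppose that $u$ exists on $[0,T]$. Let
\[
\omega_j(y)=\frac1{2\ep}\sum_{k\in\Z}e^{-|y-k\ell_j|/\ep},\qquad\phi(x)=\sum_j\phi_j(x_j),
\]
where $\phi_j$ is periodic, has mean zero, and satisfies $\phi_j''=2-2\ell_j\omega_j$. Then $\phi$ and $\na\phi$ are bounded uniformly in $\ep$. For $\mathcal I(t)=\int\phi|u|^2dx$, the virial identity reads
\begin{align*}
\mathcal I''={}&8\norm{\na u}_2^2-8\norm u_{2^*}^{2^*}\\
&+\sum_j2\ell_j\int\Big(\frac4d\omega_j|u|^{2^*}-4\omega_j|\partial_ju|^2-\omega_j'\partial_j|u|^2\Big)dx.
\end{align*}
It is justified by computing with $u_{\le K}$, since $u\in C^0H^1$ and $\cN(u)\in L^2_{t,x}$.

We have $\omega_j''=\ep^{-2}(\omega_j-\sum_k\delta_{k\ell_j})$, and $u$ vanishes at the points $k\ell_j$. Therefore
\[
-\int\omega_j'\partial_j|u|^2=\ep^{-2}\int\omega_j|u|^2\le4\int\omega_j|\partial_ju|^2.
\]
Here we used $\int_0^\infty e^{-y/\ep}|g|^2\le4\ep^2\int_0^\infty e^{-y/\ep}|g'|^2$ for $g(0)=0$, which follows by integration by parts. Hence
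\[
\mathcal I''\le16E(u_0)+C\sum_j\int\omega_j|u|^{2^*}dx.
\]
Since $\cN(u)\in L^2_{t,x}$, we have $\na|u|^{2^*}\in L^1_{t,x}$. So the integral of $|u|^{2^*}$ over $t\in[0,T]$ and the variables other than $x_j$ is a continuous function of $x_j$. It vanishes on $\ell_j\Z$. Thus the last term tends to zero in $L^1([0,T])$ as $\ep\to0$.

Integrating twice gives $0\le C(u_0)(1+T)+8E(u_0)T^2$, which bounds $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
On a flat torus, sets of measure at most some $v_0>0$ satisfy the Euclidean isoperimetric inequality \cite[Theorem 4.4]{MJ}. By symmetrization, the sharp Euclidean Sobolev inequality holds for functions supported on such sets.

Let $\mu=M(u_0)\in(0,1]$. Consider $f$ with $M(f)=\mu$ and $\norm{\na f}_2=\norm{\na W}_2$. Put $\lambda=(\mu/v_0)^{1/2}$ and $g=(|f|-\lambda)_+$. Then $|\{g>0\}|\le v_0$, so $\norm g_{2^*}\le\norm W_{2^*}$. Since $|f|^{2^*}\le g^{2^*}+2^*\lambda|f|^{2^*-1}$, we obtain
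\[
E(f)\ge E(W)-\lambda\int|f|^{2^*-1}.
\]
For $d=5$, the integral is $O(\mu^{3/4})$ by interpolation between $L^2$ and $L^{2^*}$. For $d\ge6$, it is $O(\mu^{(2^*-1)/2})$ by H\"older's inequality. Thus $E(f)\ge E(W)-C\mu^\kappa$.

The component of $u_0$ in $\Omega(\mu,E(W)-C\mu^\kappa)$ therefore lies in $\{\norm{\na f}_2<\norm{\na W}_2\}$. Theorem \ref{thm:focusing}(1) applies.
\end{proof}

\end{document}
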